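\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,fullpage}
\usepackage[colorlinks,linkcolor=black,citecolor=black,urlcolor=black]{hyperref}

\newcommand{\BQ}{\mathbb{Q}}\newcommand{\BZ}{\mathbb{Z}}\newcommand{\BF}{\mathbb{F}}
\newcommand{\BC}{\mathbb{C}}\newcommand{\BT}{\mathbb{T}}
\newcommand{\CO}{\mathcal{O}}\newcommand{\CN}{\mathcal{N}}\newcommand{\CG}{\mathcal{G}}
\newcommand{\SLp}{\mathscr{L}_p}\newcommand{\fm}{\mathfrak{m}}
\newcommand{\ov}{\overline}
\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\SL}{SL}\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Gal}{Gal}\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Fitt}{Fitt}\DeclareMathOperator{\Pf}{Pf}\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Sym}{Sym}\DeclareMathOperator{\loc}{loc}\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Frob}{Frob}
\font\cyr=wncyr10 \newcommand{\Sha}{\hbox{\cyr X}}

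\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\begin{document}
\title{Signed Iwasawa theory for universal symplectic self-dual deformations of rank two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We establish a signed Iwasawa main conjecture for the universal self-dual deformation of a
two-dimensional mod $p$ representation of $G_\BQ$, under hypotheses on the residual representation
alone. It involves a bounded $p$-adic $L$-function which interpolates central values of newforms of
all even weights and all levels at $p$. This function is non-zero on every irreducible component and
is a unit times a square $\Theta^2$. The universal zeta element is a unit times $\Theta\kappa$, where
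the class $\kappa$ plays the role of a Heegner class. The pair $(\Theta,\kappa)$ determines the order
of the Tate--Shafarevich group of each member of the family of Selmer rank zero or one. The link with
the zeta element rests on theorems of Nakamura and Fouquet--Wan.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns the family of all self-dual newforms with a given residual representation.
Its members have arbitrary weight and arbitrary reduction at $p$, and the family is not trianguline.
The local sign decomposition of Burungale, Kobayashi, Nakamura and Ota \cite{BKNO} attaches two signed
Selmer groups to it. Our main results determine their ranks and Fitting ideals, and relate them to a
bounded $p$-adic $L$-function (see Theorems~\ref{thm:A} and~\ref{thm:B}). They apply to
Tate--Shafarevich groups for both signs of the functional equation (see \S\ref{ss:app}).

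\subsection{Overview}
An Iwasawa main conjecture for a family of Galois representations needs a local condition at $p$ that
varies in the family. For ordinary families, a subrepresentation provides one. For symplectic self-dual
families of rank two, \cite{BKNO} provides two Lagrangian lines in the local cohomology, one of which is
the Bloch--Kato subgroup at any given de Rham point. Following Rubin \cite{Ru}, these lines were used
in \cite{BKNO,BKNO2} to develop anticyclotomic Iwasawa theory for CM elliptic curves. The corresponding
problem for the universal self-dual deformation is raised in \cite[\S1.5]{BKNO}.

Kato's zeta elements \cite{Ka} have been interpolated over the full deformation space by Nakamura
\cite{Na} and Colmez--Wang \cite{CW}, and Fouquet--Wan \cite{FW} proved Kato's main conjecture there. The
self-dual locus is a proper closed subspace, and these results allow the zeta element to vanish on a whole
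component of it. On such a component the Selmer group would not be torsion, and the main conjecture would
read $0=0$. The usual remedy is to twist by characters, as in the theorems of Rohrlich and Cornut--Vatsal,
but the self-dual locus has no twisting direction. Mollified moments \cite{IS} give a positive proportion
of non-zero central values, but do not say on which components they lie.

We show that this degeneration does not occur. We also show that one alternating matrix presents both
signed Selmer groups. Its Pfaffians give a square root of the $p$-adic $L$-function and a family of Selmer
classes for the forms of sign $-1$.

\subsection{The signed main conjecture}
\subsubsection{Set-up}\label{ss:setup}
Let $p\geq5$ be a prime and $S$ a finite set of \emph{odd} primes containing $p$. Let $G_S$ be the Galois
group of the maximal extension of $\BQ$ unramified outside $S\cup\{\infty\}$. Let $\CO\subset\ov{\BZ}_p$ be
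the integer ring of a finite extension of $\BQ_p$, with residue field $\BF$. Let
\[
\ov\rho:G_S\to\GL_2(\BF)
\]
be a continuous representation whose determinant is the mod $p$ cyclotomic character $\omega$. We always
assume the following.
\begin{itemize}
\item[(H1)] The image of $\ov\rho$ contains $\SL_2(\BF_p)$.
\item[(H2)] $H^0(\BQ_\ell,\ov\rho)=0$ for every $\ell\in S$.
\end{itemize}

A \emph{newform} will mean a normalized cuspidal newform of even weight and trivial character. Let $V_f$ be
its $p$-adic Galois representation, twisted to have determinant $\chi_{\rm cyc}$. We call $f$ \emph{even} or
\emph{odd} according as its root number $\varepsilon(f)$ is $+1$ or $-1$. Let $\CN$ be the set of newforms
$f$ for which $V_f$ is a representation of $G_S$ lifting $\ov\rho$. It is non-empty by Serre's conjecture,
a theorem of Khare--Wintenberger.

Each $f\in\CN$ defines a homomorphism $t\mapsto t(f)$ from the universal deformation ring of $\ov\rho$ with
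determinant $\chi_{\rm cyc}$ to $\ov\BZ_p$. Let $R$ be the quotient of this ring by the intersection of the
kernels, $\fm$ its maximal ideal, and $\BT$ the universal representation over $R$. By \cite{BKNO},
\[
H^1(\BQ_p,\BT)=H^1_+(\BQ_p,\BT)\oplus H^1_-(\BQ_p,\BT)=Rv_+\oplus Rv_-,
\]
where we choose the bases $v_\pm$ so that their Tate pairing is $1$. Write $\hat\varepsilon_p(f)$ for the
completed epsilon constant of $V_f$ at $p$, as defined in \emph{loc.~cit.}

\begin{defn}
For a compact or discrete $R$-module $B$, put
\[
\Sel_\pm(B)=\{x\in H^1(G_S,\BT\otimes_RB)\mid \loc_p(x)\in v_\pm\otimes B\}.
\]
The dual signed Selmer groups are $X_\pm=\Sel_\pm(R^\vee)^\vee$, where $\vee$ denotes the Pontryagin dual.
\end{defn}

For $\kappa\in H^1(G_S,\BT)$, let $I_\kappa$ be the smallest ideal $I\subset R$ such that $\kappa$ maps to zero in
$H^1(G_S,\BT/I\BT)$. It exists by Proposition~\ref{prop:alt}.

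\subsubsection{Main results}

\begin{thm}\label{thm:A}
Assume {\rm(H1)} and {\rm(H2)}. There exist a sign $\epsilon$, an element $\Theta\in R$ and a class
$\kappa\in H^1(G_S,\BT)$ with the following properties.
\begin{enumerate}
\item[1)] We have $\varepsilon(f)=\epsilon\cdot\hat\varepsilon_p(f)$ for all $f\in\CN$.
\item[2)] The element $\Theta$ is not a zero divisor.
\item[3)] Localization at $p$ embeds $H^1(G_S,\BT)$ into $H^1_\epsilon(\BQ_p,\BT)$, and
$\loc_p(\kappa)=\Theta\cdot v_\epsilon$.
\item[4)] The $R$-module $X_{-\epsilon}$ is torsion, $X_\epsilon$ has rank one at every minimal prime of $R$, and
\[
\Fitt^0_R(X_{-\epsilon})=(\Theta^2),\qquad \Fitt^1_R(X_\epsilon)=I_\kappa^2 .
\]
\end{enumerate}
\end{thm}

To compare with the universal zeta element $z\in H^1(G_S,\BT)$, we need two more hypotheses.
\begin{itemize}
\item[(H3)] The restriction $\ov\rho|_{G_{\BQ_p}}$ has only scalar endomorphisms, and its semisimplification is
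not a twist of $1\oplus1$ or $1\oplus\omega$.
\item[(H4)] For some $\ell\in S\setminus\{p\}$, the restriction $\ov\rho|_{G_{\BQ_\ell}}$ is a ramified extension of
$\mu$ by $\mu\omega$, where $\mu$ is the unramified quadratic character.
\end{itemize}

\begin{thm}\label{thm:B}
Assume {\rm(H1)--(H4)}.
\begin{enumerate}
\item[1)] There is a unique $\SLp\in R$ with $\loc_p(z)=\SLp\cdot v_\epsilon$. For every even $f\in\CN$ of weight $k$,
\[
\SLp(f)=\frac1{\delta_f}\cdot\frac{L_S(f,k/2)}{\Omega_f},
\]
where $\delta_f\neq0$ is defined by $\exp^*(v_\epsilon(f))=\delta_f\,\omega_f$, and $L_S$, $\omega_f$, $\Omega_f$ are as
in Theorem~\ref{thm:univ}.
\item[2)] The element $\SLp$ is not a zero divisor, and $\Fitt^0_R(X_{-\epsilon})=(\SLp)$.
\item[3)] There is a unit $u\in R^\times$ such that
\[
z=u\,\Theta\,\kappa,\qquad \SLp=u\,\Theta^2 .
\]
\end{enumerate}
\end{thm}

\begin{remark}\noindent
\begin{itemize}
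\item[i)] The formulas $\loc_p(\kappa)=\Theta v_\epsilon$, $\Fitt^1_R(X_\epsilon)=I_\kappa^2$ and $z=u\Theta\kappa$ have the
shape of the $p$-adic Waldspurger formula \cite{BDP}, of Perrin-Riou's Heegner point main conjecture \cite{PR87},
and of her conjecture on zeta elements \cite{PR93}. No imaginary quadratic field is involved here.
\item[ii)] Theorem~\ref{thm:A} does not use \cite{Na,FW}. Theorem~\ref{thm:B} combines it with those works, so it is
not a new proof of Kato's main conjecture.
\end{itemize}
\end{remark}

\subsection{Applications}\label{ss:app}
For $f\in\CN$, let $\CO_f$ be the integer ring of a finite extension of $\BQ_p$ containing the image of $R$, and put
$T_f=\BT\otimes_R\CO_f$. Let $\Sha(f)$ be the Bloch--Kato Selmer group of $T_f\otimes\BQ_p/\BZ_p$ modulo its maximal
divisible subgroup.

\begin{thm}\label{thm:C}
Assume {\rm(H1)} and {\rm(H2)}, and let $f\in\CN$.
\begin{enumerate}
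\item[1)] Let $f$ be even. Then $H^1_{\rm f}(\BQ,V_f)=0$ if and only if $\Theta(f)\neq0$, and in that case
\[
\#\Sha(f)=[\CO_f:\Theta(f)\CO_f]^2 .
\]
\item[2)] Let $f$ be odd. Then $\dim H^1_{\rm f}(\BQ,V_f)=1$ if and only if $\kappa(f)\neq0$, and in that case
\[
\#\Sha(f)=[H^1_{\rm f}(\BQ,T_f):\CO_f\kappa(f)]^2 .
\]
\item[3)] The even forms with $\Theta(f)\neq0$ are Zariski dense in $\operatorname{Spec}R$, and so are the odd ones.
\end{enumerate}
\end{thm}

Since one element $\Theta$ governs both signs, we can compare forms of opposite signs, whatever their weights and their
levels at $p$.

\begin{cor}\label{cor:cong}
Let $g\in\CN$ be even with $H^1_{\rm f}(\BQ,V_g)=0$, and let $f\in\CN$ be odd, with $\CO_f=\CO_g$. Suppose that
$T_f/J\cong T_g/J$ for a proper ideal $J$ with $[\CO_g:J]^2>\#\Sha(g)$. Then $\dim H^1_{\rm f}(\BQ,V_f)=1$, and
\[
\#\Sha(g)=\#\Sha(f)\cdot[H^1_{\rm f}(\BQ_p,T_f):\loc_pH^1_{\rm f}(\BQ,T_f)]^2 .
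\]
\end{cor}

\begin{cor}\label{cor:ell}
Let $E/\BQ$ be an elliptic curve with good reduction outside $S$, such that $\ov\rho=E[p]$ satisfies {\rm(H1)} and
{\rm(H2)}. Put $s=\dim_{\BF_p}\Sel_p(E/\BQ)$. For infinitely many $f\in\CN$, we have $H^1_{\rm f}(\BQ,V_f)=0$ and the
$\CO_f$-module $\Sha(f)$ needs at least $2\lfloor s/2\rfloor$ generators.
\end{cor}

\begin{example}
Let $E$ be the curve $y^2+y=x^3-7x+6$, of conductor $5077$ and rank three. Hypotheses (H1)--(H4) hold for
$S=\{5077,p\}$ and every supersingular prime $p\geq5$ not dividing $5078$. Both $\Theta$ and $\kappa$ vanish at $E$, so
their non-vanishing on the family cannot be seen at that point.
\end{example}

\subsection{Idea of the proof}
We first enlarge $S$ by auxiliary primes until the global cohomology is a free Lagrangian submodule of the local
cohomology. It is then the graph of an alternating matrix, and $\Theta$ and $\kappa$ are defined by Pfaffians. Auxiliary
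primes are used in this way by Bertolini--Darmon \cite{BD} and Howard \cite{Ho}. The idea of presenting a Selmer group by
a skew matrix is due to Mazur--Rubin \cite{MR}.

The main step is part 2) of Theorem~\ref{thm:A}. For it we work $q$-adically at each prime $q$ of the tame level in turn.
Kato's classes live in the cohomology of a module over the Iwasawa algebra of $\PGL_2(\BZ_q)$. Ranks of such modules are
visible in large weight, and the same rank controls every level at $q$. Hence the proportion of newforms with non-zero zeta
element does not depend on the level at $q$. By the relative parity theorem of \cite{BKNO}, this becomes a statement about
central values of even forms. That statement no longer mentions $q$, so we can pass to the next prime. The induction starts at
level one, with a theorem of Jin \cite{Jin}. Ranks of Iwasawa modules were used to count automorphic forms by
Calegari--Emerton \cite{CE} and, in the weight aspect, by Marshall \cite{Ma} and Fu \cite{Fu}.

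\subsection{Vistas}
Our results fall short of the central expectation for this family. Greenberg \cite{Gr} predicts that only finitely many
$f\in\CN$ have analytic rank greater than one. We have not been able to prove this, nor that $\Theta$ is prime to $p$. The
class $\kappa$ is constructed by Galois cohomology, and we do not show that its specializations come from algebraic cycles.
We exclude the prime $2$ from $S$ because the parity theorem that we use is stated for odd primes.

\subsection{Contents}
Section~\ref{s:bck} states the results that we quote. Section~\ref{s:alt} constructs the alternating matrix, and
section~\ref{s:tower} studies zeta elements in towers of modular curves. Section~\ref{s:proofs} proves the results above.

\section{Background}\label{s:bck}

\subsection{Notation}
We fix embeddings of $\ov\BQ$ into $\BC$ and into each $\ov\BQ_q$. Let $q$ be an odd prime. When $q$ is under discussion,
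$V_f$ denotes the self-dual $q$-adic representation of a newform $f$. By theorems of Deligne, Carayol and Saito, its
Weil--Deligne representations are pure of weight $-1$, and its global epsilon constant is $\varepsilon(f)$. Purity gives
\begin{equation}\label{eq:pure}
H^i(\BQ_\ell,V_f)=0\ \ (\ell\neq q,\ i\geq0),\qquad H^0(\BQ_q,V_f)=H^2(\BQ_q,V_f)=0,\qquad H^1_{\rm f}(\BQ_q,V_f)=\ker(\exp^*).
\end{equation}
If $\Sigma$ is a finite set of primes containing $q$ and the divisors of the level, the Euler characteristic formula reads
\begin{equation}\label{eq:euler}
\dim H^1(G_\Sigma,V_f)=1+\dim H^2(G_\Sigma,V_f).
\end{equation}

\subsection{Local signs and parity}

\begin{thm}[{\cite[Thm.~1.3 and \S2.7]{BKNO}}]\label{thm:lsd}
Under {\rm(H2)}, the module $H^1(\BQ_p,\BT)$ is free of rank two, its Tate pairing is symmetric and perfect, and
$H^1(\BQ_p,\BT\otimes B)=H^1(\BQ_p,\BT)\otimes B$ for finitely generated $B$. It is the direct sum of two isotropic lines
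$Rv_\pm$. For $f\in\CN$,
\[
H^1_{\rm f}(\BQ_p,T_f)=\CO_f\cdot v_{-\hat\varepsilon_p(f)}(f).
\]
\end{thm}

If $f$ has weight $k$ and level prime to $p$, then $\hat\varepsilon_p(f)=(-1)^{k/2-1}$.

\begin{thm}[{\cite[Thms.~1.11 and 1.12]{BKNO}}]\label{thm:parity}
Let $q$ be an odd prime, and put $\pi(f)=\varepsilon(f)\,(-1)^{\dim H^1_{\rm f}(\BQ,V_f)}$.
\begin{enumerate}
\item[1)] If $V_f$ and $V_g$ have isomorphic semisimplified reductions, then $\pi(f)=\pi(g)$.
\item[2)] If the reduction of $V_f$ is irreducible, then $\pi(f)=1$.
\end{enumerate}
\end{thm}

Part 2) is due to Nekov\'a\v{r} \cite{Ne}. Part 1) is stated in \cite{BKNO} for lattices with symplectically isomorphic
reductions. Such lattices exist after enlarging the coefficient field. Indeed, over a ramified extension each representation
has a lattice with semisimple reduction, and in rank two any isomorphism is symplectic up to a scalar.

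\subsection{Zeta elements}

\begin{thm}[{Kato \cite[Thms.~12.5 and 14.2]{Ka}}]\label{thm:kato}
Let $f$ be a newform of weight $k$. Let $z_f\in H^1(G_\Sigma,V_f)$ be the specialization of Kato's zeta element at the
central twist, which is well defined up to a non-zero scalar. Then $\exp^*(z_f)\neq0$ if and only if $L(f,k/2)\neq0$, and in
that case $H^1_{\rm f}(\BQ,V_f)=0$.
\end{thm}

By \eqref{eq:pure}, \eqref{eq:euler} and Poitou--Tate duality, it follows that
\begin{equation}\label{eq:good}
L(f,k/2)\neq0\ \Longrightarrow\ H^2(G_\Sigma,V_f)=0\ \text{ and $z_f$ is a basis of $H^1(G_\Sigma,V_f)$.}
\end{equation}

By (H1), the complex $R\Gamma(G_S,\BT)$ is represented by $[R^{a+1}\xrightarrow{D}R^a]$ in degrees $1$ and $2$, for some $a$.
The signed maximal minors of $D$ form an element $m(D)$ of $\ker D=H^1(G_S,\BT)$. It generates the image of the inverse
determinant of the complex.

\begin{thm}[{Nakamura \cite{Na}, Fouquet--Wan \cite{FW}}]\label{thm:univ}
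Assume {\rm(H1)--(H4)}. There exists $z\in H^1(G_S,\BT)$ with the following properties.
\begin{enumerate}
\item[1)] For $f\in\CN$ of weight $k$, we have $\exp^*(z(f))=\dfrac{L_S(f,k/2)}{\Omega_f}\,\omega_f$. Here $L_S$ omits the Euler
factors at $S$, $\omega_f$ is the de Rham class of $f$, and $\Omega_f$ is Kato's period for the lattice $T_f$, normalized by a basis
of an eigenspace of complex conjugation on $\BT$.
\item[2)] We have $z\in R^\times\cdot m(D)$.
\end{enumerate}
\end{thm}

Part 1) comes from the universal zeta morphism of \cite{Na}, and part 2) is the universal main conjecture of \cite{FW}. Both are
proved over the full deformation space, and the statements above follow by base change to $R$.

\section{Signed Selmer groups and alternating matrices}\label{s:alt}

In this section we assume (H1) and (H2). For $\ell\in S\setminus\{p\}$, hypothesis (H2), local duality and the local Euler
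characteristic formula give
\begin{equation}\label{eq:tame}
H^i(\BQ_\ell,\BT\otimes B)=0\qquad\text{for all $i$ and $B$.}
\end{equation}

\subsection{The presentation}

\begin{prop}\label{prop:alt}
Let $e$ be a sign and $r=\dim_\BF\Sel_e(\BF)$. There exist an alternating matrix $\widetilde A=(a_{ij})_{0\leq i,j\leq r}$ over
$R$ and an isomorphism, functorial in the compact or discrete module $B$,
\[
H^1(G_S,\BT\otimes B)\cong\{x\in B^{r+1}\mid(\widetilde Ax)_i=0\text{ for }1\leq i\leq r\},
\]
under which $\loc_p(x)=v_{-e}\otimes x_0+v_e\otimes(\widetilde Ax)_0$. In particular, for $A=(a_{ij})_{1\leq i,j\leq r}$,
\begin{equation}\label{eq:sel}
\Sel_e(B)=\ker(A\mid B^r),\qquad\Sel_{-e}(B)=\ker(\widetilde A\mid B^{r+1}).
\end{equation}
\end{prop}

\begin{proof}
We first work with finite modules over $R_n=R/\fm^n$. Put $\BT_n=\BT\otimes R_n$, and let $c$ be a complex conjugation.

\emph{Auxiliary primes.} Let $K$ be the field cut out by $\BT_n$. Call a prime $\ell\notin S$ admissible if $\Frob_\ell$ is
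conjugate to $c$ in $\Gal(K/\BQ)$. Then $\ell=-1$ in $R_n$, and $\BT_n\cong R_n\oplus R_n(1)$ over $\BQ_\ell$. As
$\ell\not\equiv1\bmod p$, we obtain
\[
H^1(\BQ_\ell,\BT\otimes B)=H^1(\BQ_\ell,B)\oplus H^1(\BQ_\ell,B(1))\cong B\oplus B,\qquad H^2(\BQ_\ell,\BT\otimes B)\cong B.
\]
Denote the two coordinates on $H^1$ by $x_\ell$ and $y_\ell$. The unramified classes are those with $y_\ell=0$. For $B=R_n$ both
summands are isotropic, and we scale $y_\ell$ so that the Tate pairing is $x_\ell y'_\ell+y_\ell x'_\ell$.

Let $s\in H^1(G_S,\ov\rho)$ be non-zero. We claim that $x_\ell(s)\neq0$ for infinitely many admissible $\ell$. By (H1), some
element acts on $\ov\rho$ by $-1$, and a suitable $p$-power of it acts on $\BT_n$ by $-1$. Hence $H^1(\Gal(K/\BQ),\ov\rho)=0$, and
$s$ restricts to a non-zero homomorphism on $G_K$. Its image spans $\ov\rho$ by irreducibility, so there is $h\in G_K$ with
$s(h)\notin(c-1)\ov\rho$. Since $s(ch)\equiv s(h)\bmod(c-1)\ov\rho$, the claim follows from Chebotarev's theorem applied to $ch$.

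We can therefore choose a set $Q=\{\ell_1,\dots,\ell_r\}$ of admissible primes such that
\begin{equation}\label{eq:Q}
(x_{\ell_1},\dots,x_{\ell_r}):\Sel_e(\BF)\xrightarrow{\ \sim\ }\BF^r .
\end{equation}
Put $x_i=x_{\ell_i}$ and $y_i=y_{\ell_i}$, and define $x_0,y_0$ by $\loc_p=v_{-e}\otimes x_0+v_e\otimes y_0$.

\emph{Freeness.} We show that
\[
x=(x_0,\dots,x_r):H^1(G_{S\cup Q},\BT\otimes B)\longrightarrow B^{r+1}
\]
is bijective. Let $B=\BF$ and $x(s)=0$. For $s'\in\Sel_e(\BF)$, global reciprocity and \eqref{eq:tame} give
$\sum_{i\geq1}y_i(s)x_i(s')=0$. So $y_i(s)=0$ for $i\geq1$ by \eqref{eq:Q}. Thus $s\in\Sel_e(\BF)$, and $s=0$ by \eqref{eq:Q}
again. Injectivity for all $B$ follows by induction on the length.

The map $H^2(G_{S\cup Q},\BT\otimes B)\to\bigoplus_iH^2(\BQ_{\ell_i},\BT\otimes B)=B^r$ is surjective by Poitou--Tate duality,
because $H^0(\BQ,\BT\otimes B^\vee)=0$. The Euler characteristic formula now gives
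\[
\#H^1(G_{S\cup Q},\BT\otimes B)=\#B\cdot\#H^2(G_{S\cup Q},\BT\otimes B)\geq\#B^{r+1},
\]
which proves bijectivity.

\emph{The matrix.} By functoriality in $B$, we have $(y_0,\dots,y_r)=\widetilde A_nx$ for a matrix $\widetilde A_n$ over $R_n$.
Global reciprocity for $B=R_n$ states that $\sum_{i=0}^r(x_iy_i'+y_ix_i')=0$ for any two classes. As $p$ is odd,
$\widetilde A_n$ is alternating. The subgroup $H^1(G_S,\BT\otimes B)$ is cut out by $y_1=\dots=y_r=0$. This proves the proposition
for finite $R_n$-modules.

\emph{The limit.} Let $\mathcal P_n$ be the set of pairs, consisting of a matrix and a functorial isomorphism, for which the proposition
holds for finite $R_n$-modules. We have shown that it is non-empty. It is finite, since the functor in question is $\Hom(Y_n,-)$ for a
finite module $Y_n$. Reduction defines maps $\mathcal P_{n+1}\to\mathcal P_n$, and any element of the non-empty set
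$\varprojlim\mathcal P_n$ gives the result for all finite $B$. The general case follows by passing to limits.
\end{proof}

\subsection{Definition of $\Theta$ and $\kappa$}\label{ss:def}
An alternating matrix over a field has even rank. So the dimensions of $\Sel_+(\BF)$ and $\Sel_-(\BF)$ have opposite parities by
\eqref{eq:sel}. Each of these spaces contains $\ker(\loc_p)$ with codimension at most one, and hence
\begin{equation}\label{eq:diff}
|\dim\Sel_+(\BF)-\dim\Sel_-(\BF)|=1 .
\end{equation}

Let $\epsilon$ be the sign for which $\dim\Sel_\epsilon(\BF)$ is odd. From now on we apply Proposition~\ref{prop:alt} with
$e=-\epsilon$, so that $r$ is even and $A\equiv0\bmod\fm$. Let $\widetilde A^{(i)}$ be obtained from $\widetilde A$ by deleting the
$i$-th row and column.

\begin{defn}
Put $\Theta=\Pf(A)$ and $\kappa=\big((-1)^i\Pf(\widetilde A^{(i)})\big)_{0\leq i\leq r}$.
\end{defn}

The classical identities for an alternating matrix of odd size give
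\begin{equation}\label{eq:pf}
\kappa_0=\Theta,\qquad\widetilde A\kappa=0,\qquad\operatorname{adj}(\widetilde A)=(\kappa_i\kappa_j)_{i,j}.
\end{equation}
Thus $\kappa$ is a class in $H^1(G_S,\BT)$ with $\loc_p(\kappa)=\Theta v_\epsilon$, and $I_\kappa=(\kappa_0,\dots,\kappa_r)$.

\section{Zeta elements in the modular tower}\label{s:tower}

The aim of this section is the following input to Theorem~\ref{thm:A}.

\begin{prop}\label{prop:nv}
Let $N$ be an odd positive integer. As $k\to\infty$, the number of even newforms $f$ of level $N$ and weight $k$ with
$L(f,k/2)=0$ is $o(k)$.
\end{prop}

Throughout, $q$ is an odd prime and $k$ runs over even integers. Implied constants may depend on everything except $k$.

\subsection{Coinvariants of Iwasawa modules}
Put $\CG=\PGL_2(\BZ_q)$, and let $\CG_1$ be the kernel of reduction modulo $q$. It is isomorphic to the first congruence subgroup of
$\SL_2(\BZ_q)$. Put $\Lambda=\BZ_q[\![\CG]\!]$ and $\Lambda_1=\BZ_q[\![\CG_1]\!]$. Let
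\[
W_k=\Sym^{k-2}(\ov\BQ_q^{\,2})\otimes{\det}^{1-k/2},
\]
a representation of $\CG$. For a finitely generated $\Lambda$-module $C$ and an open subgroup $U\subset\CG$, consider the coinvariants
\[
C_{k,U}=(C\otimes_{\BZ_q}W_k)_U .
\]
This is a right exact functor of $C$.

\begin{lem}\label{lem:rank}
Put $\rk C=\operatorname{rank}_{\Lambda_1}(C)/[\CG:\CG_1]$. For every open $U\subset\CG$, we have
\[
\dim C_{k,U}=\rk C\cdot[\CG:U]\cdot k+o(k).
\]
\end{lem}

\begin{proof}
Suppose first that $C$ is torsion over $\Lambda_1$. For $U=\CG_1$ the bound $o(k)$ is due to Marshall \cite{Ma}, and Fu \cite{Fu}
improved it to $O(1)$. For general $U$, the space $C_{k,U}$ is a quotient of $C'_{k,\CG_1}$, where
$C'=C\otimes\BZ_q[\CG_1/U\cap\CG_1]$ is again torsion. So the lemma holds for torsion modules.

The group $\CG$ has no non-trivial finite normal subgroup. Hence $\BF_q[\![\CG]\!]$ is a prime ring by \cite[Thm.~A]{AB}, and so is
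$\Lambda$. The localization $\mathcal Q$ of $\Lambda$ at $\Lambda_1\setminus\{0\}$ is prime and Artinian, hence simple. Therefore
$(\mathcal Q\otimes_\Lambda C)^a\cong\mathcal Q^b$ for some $a>0$ and $b\geq0$, and $b/a=\rk C$. Clearing denominators, we obtain maps
$\Lambda^b\to C^a$ and $C^a\to\Lambda^b$ with torsion cokernels. It follows that
\[
a\dim C_{k,U}=b\dim\Lambda_{k,U}+o(k)=b\,[\CG:U]\,(k-1)+o(k).\qedhere
\]
\end{proof}

Let $\Sigma$ be a finite set of primes containing $q$. Let $M$ be a finitely generated $\Lambda$-module with a continuous
$\Lambda$-linear action of $G_\Sigma$. The $\Lambda$-modules $H^i(G_\Sigma,M)$ are finitely generated \cite{LS}. Since $G_\Sigma$ has
$q$-cohomological dimension two, the functor $H^2$ is right exact, and so
\begin{equation}\label{eq:H2}
H^2(G_\Sigma,M_{k,U})=H^2(G_\Sigma,M)_{k,U}.
\end{equation}
All residual constituents of $M_{k,U}$ occur in the finite module $M\otimes_{\Lambda_1}\BF_q$, after extension of scalars. Hence, for
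every subquotient $V$ of $M_{k,U}$,
\begin{equation}\label{eq:bound}
\dim H^i(G_\Sigma,V)=O(\dim V).
\end{equation}

\begin{lem}\label{lem:span}
Let $Z\subset H^1(G_\Sigma,M)$ be a $\Lambda$-submodule, and let $Z(k,U)$ be the image of $Z_{k,U}$ in $H^1(G_\Sigma,M_{k,U})$. There is
a constant $\varrho$, independent of $U$, such that
\[
\dim Z(k,U)=\varrho\cdot[\CG:U]\cdot k+o(k).
\]
\end{lem}

\begin{proof}
Generators of $Z$ define an extension $0\to M\to E\to\Lambda^s\to0$ of $\Lambda[G_\Sigma]$-modules. It splits over $\Lambda$, so it
remains exact after applying $(\,\cdot\,)_{k,U}$. The image of the resulting connecting map is $Z(k,U)$. Thus
\[
\dim Z(k,U)=s\dim\Lambda_{k,U}-\dim H^0(G_\Sigma,E_{k,U})+\dim H^0(G_\Sigma,M_{k,U}).
\]
The image of $G_\Sigma$ in the automorphism group of $E$ has an open pro-$q$ subgroup. It is therefore topologically generated by
finitely many elements $g_1,\dots,g_t$. Let $C$ be the cokernel of $(g_i-1)_i:E\to E^t$. Then
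\[
\dim H^0(G_\Sigma,E_{k,U})=\dim C_{k,U}-(t-1)\dim E_{k,U},
\]
and there is a similar formula for $M$. Now apply Lemma~\ref{lem:rank} to each term.
\end{proof}

\subsection{Completed homology and Kato's classes}\label{ss:tower}
Let $N'$ be a positive integer prime to $q$, and let $\Sigma$ be the set of primes dividing $N'q$. For open $U\subset\CG$, let $Y_U$ be the
modular curve over $\BQ$ with level $\Gamma_0(N')$ away from $q$, and with level the preimage of $U$ at $q$. Put
\[
M(N')=\varprojlim_UH^1(Y_{U,\ov\BQ},\BZ_q(1)),
\]
where the limit is taken along trace maps. By Poincar\'e duality these groups are groups of modular symbols. Manin's presentation shows that
$M(N')$ is finitely generated over $\Lambda$, and that
\begin{equation}\label{eq:spec}
M(N')_{k,U}=H^1\big(Y_{U,\ov\BQ},\Sym^{k-2}\mathcal H\big)(k/2).
\end{equation}
Here $\mathcal H$ is the first $\ov\BQ_q$-cohomology of the universal elliptic curve. The operator $T_\ell$ on $M(N')$, for
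$\ell\notin\Sigma$, acts on the $f$-part of \eqref{eq:spec} by $a_\ell(f)\ell^{1-k/2}$. The Eisenstein part of \eqref{eq:spec} has dimension
$O(1)$.

Let $U_m\subset\CG$ be the subgroup of matrices that are upper triangular modulo $q^m$. Then $U_0=\CG$ and $Y_{U_m}=Y_0(N'q^m)$.

\begin{lem}\label{lem:Z}
Fix $m\geq0$. There is a Hecke-stable $\Lambda$-submodule $Z\subset H^1(G_\Sigma,M(N'))$ with the following property. Let $0\leq i\leq m$, and
let $f$ be a newform of level $N'q^i$ and weight $k$. Then the projection of $Z(k,U_i)$ to $H^1(G_\Sigma,V_f)$ is contained in
$\ov\BQ_qz_f$, with equality for all but $O(1)$ such $f$.
\end{lem}

\begin{proof}
Fix integers $c,d>1$ that are prime to $6q$ and congruent to $1$ modulo $N'q^m$. Kato's elements
${}_{c,d}z_{N'q^n,N'q^n}\in K_2(Y(N'q^n))$ are norm compatible for $n\geq1$ \cite[\S2]{Ka}. Take their Chern classes modulo $q^n$, twist by
$\zeta_{q^n}^{\otimes-1}$, translate by $\GL_2(\BZ/N')\times\GL_2(\BZ_q)$, and take traces to $Y_U$. In the limit this gives classes in
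$H^1(G_\Sigma,M(N'))$. Let $Z$ be the module that they generate over $\Lambda$ and the operators $T_\ell$.

Specialization at a monomial of $W_k$ is Kato's moment map \cite[\S8.4]{Ka} at the central twist. So the projection in question is spanned by the
central specializations of the classes
\[
{}_{c,d}z^{(q)}_{q^n}(f,k,j,\xi,\Sigma),\qquad 1\leq j\leq k-1,\quad\xi\in\SL_2(\BZ).
\]
By \cite[\S\S13.9--13.10]{Ka}, such a specialization is the product of three factors:
\begin{itemize}
\item the zeta element attached to the modular symbol $\delta(f,j,\xi)$;
\item Euler factors at the primes dividing $N'$, which are non-zero by purity;
\item a number $(c^2-c^{\,a-j})(d^2-d^{\,b+j})$, where the integers $a,b$ depend only on $k$.
\end{itemize}
The first factor is a multiple of $z_f$, which proves the inclusion. The multiplier is non-zero if $\delta(f,j,\xi)$ has a non-zero component in a
certain eigenspace of complex conjugation. The third factor vanishes for at most two values of $j$.

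The symbols $\delta(j,\xi)$ span the cohomology of $Y_0(N'q^i)$ in weight $k$ \cite[Thm.~13.6]{Ka}. If we omit two values of $j$, the remaining symbols
span a subspace of codimension at most $2[\SL_2(\BZ):\Gamma_0(N'q^i)]$. The quotient by this subspace surjects onto a direct sum of lines, one for each $f$
where equality fails. Hence there are $O(1)$ such $f$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:nv}}
We use induction on the number of prime factors of $N$. For $N=1$, Jin \cite{Jin} proved that $L(f,k/2)\neq0$ for every eigenform of weight divisible by
four, that is, for every even form.

Now let $N=N'q^m$ with $q\nmid N'$, and assume the proposition for $N'$. Fix a sign $\eta$. Take the quotient of $M(N')$ by the images of the degeneracy maps
from $M(N'/\ell)$, for all primes $\ell\mid N'$. Let $M$ be the $\eta$-eigenspace of the Atkin--Lehner involution $w_{N'}$ on this quotient. By right exactness,
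the cuspidal part of $M_{k,U_i}$ is a direct sum of copies of the $V_f$, where $f$ runs over the newforms of weight $k$ and level $N'q^j$, $j\leq i$, with
$w_{N'}$-eigenvalue $\eta$. Those with $j=i$ occur once. We write $Z$ also for the image in $H^1(G_\Sigma,M)$ of the module in Lemma~\ref{lem:Z}.

\emph{Step 1: level prime to $q$.} Let $k\to\infty$ subject to $(-1)^{k/2}\eta=1$. All newforms occurring in $M_{k,U_0}$ are then even. By the induction hypothesis,
all but $o(k)$ of them satisfy \eqref{eq:good}. The space $Z(k,U_0)$ is Hecke-stable, so it is the direct sum of its projections to the Hecke eigenspaces. By
\eqref{eq:bound} and Lemma~\ref{lem:Z},
\[
\dim H^2(G_\Sigma,M_{k,U_0})=o(k),\qquad\dim Z(k,U_0)=\tfrac12\dim M_{k,U_0}+o(k).
\]
In view of \eqref{eq:H2} and Lemmas~\ref{lem:rank} and~\ref{lem:span}, this means that
\begin{equation}\label{eq:ranks}
\rk H^2(G_\Sigma,M)=0,\qquad\varrho=\tfrac12\rk M .
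\end{equation}

\emph{Step 2: level $N$.} We apply the same lemmas to $U_m$, now for all even $k$. By \eqref{eq:ranks} and \eqref{eq:euler},
\[
\dim H^2(G_\Sigma,M_{k,U_m})=o(k),\qquad\dim H^1(G_\Sigma,M_{k,U_m})=\tfrac12\dim M_{k,U_m}+o(k)=\dim Z(k,U_m)+o(k).
\]
So $Z(k,U_m)$ has codimension $o(k)$. Consider the newforms $f$ of level $N$, weight $k$ and $w_{N'}$-eigenvalue $\eta$. For all but $o(k)$ of them,
$Z(k,U_m)$ surjects onto $H^1(G_\Sigma,V_f)$. This space is non-zero by \eqref{eq:euler}, so Lemma~\ref{lem:Z} shows that
\begin{equation}\label{eq:basis}
z_f\ \text{ is a basis of }\ H^1(G_\Sigma,V_f).
\end{equation}

\emph{Step 3: parity.} The module $M$ is the finite direct sum of its localizations $M_{\mathfrak n}$ at the maximal ideals of its Hecke algebra. If
$\rk M_{\mathfrak n}=0$, then $o(k)$ of our forms belong to $\mathfrak n$ by Lemma~\ref{lem:rank}, and we discard them.

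Suppose that $\rk M_{\mathfrak n}>0$. By the same lemma, $\gg k$ newforms of level $N'$ with $w_{N'}$-eigenvalue $\eta$ belong to $\mathfrak n$ in every large weight
$k$. By the induction hypothesis, one such form $g$ has non-zero central value. Then $\pi(g)=1$ by Theorem~\ref{thm:kato}, and the same holds for the conjugates of $g$
over $\BQ_q$. So $\pi(f)=1$ for every $f$ belonging to $\mathfrak n$, by Theorem~\ref{thm:parity}~1).

Finally, let $f$ be even, with $\pi(f)=1$ and satisfying \eqref{eq:basis}. The subspace $H^1_{\rm f}(\BQ,V_f)$ of the line $\ov\BQ_qz_f$ has even dimension, so it is zero.
By \eqref{eq:pure} we have $\exp^*(z_f)\neq0$, and hence $L(f,k/2)\neq0$. Taking both values of $\eta$ completes the induction.\qed

\section{Proofs of the main results}\label{s:proofs}

We return to the setting of \S\ref{ss:setup}, with $\epsilon$, $A$, $\widetilde A$, $\Theta$ and $\kappa$ as in \S\ref{ss:def}. Let $f\in\CN$, and let $B$ be one of
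$\CO_f$, $\CO_f[1/p]$ and $\CO_f[1/p]/\CO_f$. By Theorem~\ref{thm:lsd}, \eqref{eq:tame} and \eqref{eq:sel},
\begin{equation}\label{eq:BK}
H^1_{\rm f}(\BQ,T_f\otimes B)=
\begin{cases}
\ker(A(f)\mid B^r)&\text{if }\hat\varepsilon_p(f)=\epsilon,\\
\ker(\widetilde A(f)\mid B^{r+1})&\text{if }\hat\varepsilon_p(f)=-\epsilon.
\end{cases}
\end{equation}
The Selmer rank is even in the first case and odd in the second. So Theorem~\ref{thm:parity}~2) gives
\begin{equation}\label{eq:sign}
\varepsilon(f)=\epsilon\cdot\hat\varepsilon_p(f).
\end{equation}

\subsection{Newforms on a component}
For $\ell\neq p$, the Swan conductor at $\ell$ of a lift of $\ov\rho$ is that of $\ov\rho$. So we may fix an integer $N$, supported on $S\setminus\{p\}$, which is
divisible by the prime-to-$p$ level of every $f\in\CN$. It is odd.

\begin{lem}\label{lem:dense}
Let $t\in R$ be non-zero. For every large even $k$, there are $\gg k$ forms $f\in\CN$ of weight $k$ and level dividing $N$ with $t(f)\neq0$.
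\end{lem}

\begin{proof}
We use \S\ref{ss:tower} with $q=p$. Let $M$ be the localization of $M(N)\otimes_{\BZ_p}\CO$ at the maximal ideal attached to $\ov\rho$, and form $M_{k,U}$ by tensoring over
$\CO$. All forms occurring in its finite layers belong to $\CN$. Hence $R$ acts on $M$, the trace of $\Frob_\ell$ acting as $T_\ell$. These traces topologically generate $R$
over $\CO$, as $\ov\rho$ is absolutely irreducible. So $t$ acts on the $f$-part of $M_{k,U}$ by $t(f)$. Every $f\in\CN$ occurs in some $M_{k,U}$, and therefore $tM\neq0$.

We claim that $M$ is torsion-free over $\Lambda_1$. The maximal ideal is not Eisenstein, so $M$ is also a direct summand of $\varprojlim_UH_1(Y_U(\BC),\CO)$. The curve
$Y_{\CG_1}(\BC)$ is homotopy equivalent to a finite graph, and the tower above it is unramified with group $\CG_1$. Hence this limit embeds into the free
$\CO[\![\CG_1]\!]$-module on the edges of the graph. This proves the claim.

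It follows that $\rk(M/tM)<\rk M$. By Lemma~\ref{lem:rank}, whose proof applies verbatim over $\CO$, the image of $t$ on $M_{k,\CG}$ has dimension $\gg k$. Each newform occurs in
$M_{k,\CG}$ with bounded multiplicity, and the lemma follows.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:A}}
Part 1) is \eqref{eq:sign}.

For part 2), let $t\in R$ be non-zero, and let $k$ be large with $(-1)^{k/2-1}=\epsilon$. The $\gg k$ forms of Lemma~\ref{lem:dense} are even by \eqref{eq:sign}. By
Proposition~\ref{prop:nv}, applied to the divisors of $N$, one of them satisfies $L(f,k/2)\neq0$. Then $H^1_{\rm f}(\BQ,V_f)=0$ by Theorem~\ref{thm:kato}, and so
$\Theta(f)^2=\det A(f)\neq0$ by \eqref{eq:BK}. Hence $t\Theta\neq0$.

For part 3), let $x\in H^1(G_S,\BT)\subset R^{r+1}$. If $x_0=0$, then $(x_1,\dots,x_r)\in\ker A$, so $\Theta^2x=0$ and $x=0$. In particular $\loc_p$ is injective. For arbitrary $x$,
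this argument applies to $\Theta x-x_0\kappa$, and gives $\Theta x=x_0\kappa$. By \eqref{eq:pf} we get $\Theta\widetilde Ax=0$. So $\widetilde Ax=0$, and $\loc_p(x)=x_0v_\epsilon$.

For part 4), dualizing \eqref{eq:sel} shows that $X_{-\epsilon}$ and $X_\epsilon$ are the cokernels of the transposes of $A$ and $\widetilde A$. The Fitting ideals are
then given by $\det A=\Theta^2$ and by \eqref{eq:pf}. At a minimal prime $\Theta$ is a unit, so both matrices have rank $r$. This gives the ranks of $X_{-\epsilon}$ and
$X_\epsilon$.\qed

\subsection{Proof of Theorem~\ref{thm:B}}
Let $D'$ be the matrix formed by the rows $1,\dots,r$ of $\widetilde A$. The functor $B\mapsto H^1(G_S,\BT\otimes B)$ is the kernel of $D$, and also the kernel of $D'$. So the transposes of
$D$ and $D'$ present the same module, each with one more generator than relations. Over a local ring, two such presentations become isomorphic after adding identity matrices.
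Consequently $m(D)$ and $m(D')$ agree up to a unit.

Up to sign, $m(D')$ is the column of index $0$ of $\operatorname{adj}(\widetilde A)$. By \eqref{eq:pf} this column is $\Theta\kappa$. Theorem~\ref{thm:univ}~2) now gives $z=u\Theta\kappa$ for a
unit $u$, and so $\loc_p(z)=u\Theta^2v_\epsilon$. This proves the existence of $\SLp$ and part 3). Part 2) then follows from Theorem~\ref{thm:A}.

If $f$ is even, then $\ker(\exp^*)$ is spanned by $v_{-\epsilon}(f)$, by \eqref{eq:sign} and Theorem~\ref{thm:lsd}. So $\delta_f\neq0$, and the formula in part 1) follows from
Theorem~\ref{thm:univ}~1).\qed

\subsection{Proofs of the applications}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
By \eqref{eq:BK} and \eqref{eq:sign}, the module $\Sha(f)$ is the direct sum of the $\CO_f/d\CO_f$, where $d$ runs over the non-zero elementary divisors of $A(f)$ if $f$ is even, and of
$\widetilde A(f)$ if $f$ is odd. Part 1) follows, since $\det A(f)=\Theta(f)^2$.

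Let $f$ be odd. By \eqref{eq:pf}, the $r\times r$ minors of $\widetilde A(f)$ generate the ideal $(\kappa_0(f),\dots,\kappa_r(f))^2$. So $\widetilde A(f)$ has rank $r$ if and only if
$\kappa(f)\neq0$, and then $\#\Sha(f)$ is the index of this ideal. In that case $H^1_{\rm f}(\BQ,T_f)$ is the saturation of $\CO_f\kappa(f)$ in $\CO_f^{r+1}$. This proves part 2).

For part 3), let $t\neq0$ and apply Lemma~\ref{lem:dense} to $t\Theta\neq0$. By \eqref{eq:sign}, the two classes of $k$ modulo $4$ give forms of the two signs.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:cong}]
We have $\Theta(f)\equiv\Theta(g)\bmod J$. By Theorem~\ref{thm:C}~1), the ideal $J$ is strictly contained in $\Theta(g)\CO_g$. So $\Theta(f)$ and $\Theta(g)$ generate the same non-zero ideal. Since
$\loc_p\kappa(f)=\Theta(f)v_\epsilon(f)$, we have $\kappa(f)\neq0$ and
\[
[\CO_f:\Theta(f)\CO_f]=[H^1_{\rm f}(\BQ_p,T_f):\loc_pH^1_{\rm f}(\BQ,T_f)]\cdot[H^1_{\rm f}(\BQ,T_f):\CO_f\kappa(f)].
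\]
Square this equality and apply Theorem~\ref{thm:C}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:ell}]
By Theorem~\ref{thm:lsd} and \eqref{eq:tame}, the group $\Sel_p(E/\BQ)$ is one of $\Sel_\pm(\BF_p)$. So $r\geq s-1$ by \eqref{eq:diff}, and $r\geq2\lfloor s/2\rfloor$ since $r$ is even. Let $f$ be even with
$\Theta(f)\neq0$. As $A\equiv0\bmod\fm$, the module $\Sha(f)$ needs exactly $r$ generators. By Lemma~\ref{lem:dense}, such forms exist in infinitely many weights.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AB} K.~Ardakov and K.~A.~Brown, \emph{Primeness, semiprimeness and localisation in Iwasawa algebras}, Trans. Amer. Math. Soc. \textbf{359} (2007), 1499--1515.

\bibitem{BD} M.~Bertolini and H.~Darmon, \emph{Iwasawa's main conjecture for elliptic curves over anticyclotomic $\BZ_p$-extensions}, Ann. of Math. \textbf{162} (2005), 1--64.

\bibitem{BDP} M.~Bertolini, H.~Darmon and K.~Prasanna, \emph{Generalized Heegner cycles and $p$-adic Rankin $L$-series}, Duke Math. J. \textbf{162} (2013), 1033--1148.

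\bibitem{BKNO} A.~Burungale, S.~Kobayashi, K.~Nakamura and K.~Ota, \emph{A local sign decomposition for symplectic self-dual Galois representations of rank two}, arXiv preprint, August 2025.

\bibitem{BKNO2} A.~Burungale, S.~Kobayashi, K.~Nakamura and K.~Ota, \emph{Anticyclotomic Iwasawa theory of CM elliptic curves at ramified primes}, arXiv:2608.06879.

\bibitem{CE} F.~Calegari and M.~Emerton, \emph{Bounds for multiplicities of unitary representations of cohomological type in spaces of cusp forms}, Ann. of Math. \textbf{170} (2009), 1437--1446.

\bibitem{CW} P.~Colmez and S.~Wang, \emph{Une factorisation de la cohomologie compl\'et\'ee et du syst\`eme de Beilinson--Kato}, arXiv:2104.09200.

\bibitem{FW} O.~Fouquet and X.~Wan, \emph{The Iwasawa main conjecture for universal families of modular motives}, arXiv:2107.13726.

\bibitem{Fu} W.~Fu, \emph{Sharp bounds on multiplicities of Bianchi modular forms}, Ann. of Math. \textbf{200} (2024), 123--152.

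\bibitem{Gr} R.~Greenberg, \emph{Elliptic curves and $p$-adic deformations}, in: Elliptic curves and related topics, CRM Proc. Lecture Notes \textbf{4} (1994), 101--110.

\bibitem{Ho} B.~Howard, \emph{Bipartite Euler systems}, J. Reine Angew. Math. \textbf{597} (2006), 1--25.

\bibitem{IS} H.~Iwaniec and P.~Sarnak, \emph{The non-vanishing of central values of automorphic $L$-functions and Landau--Siegel zeros}, Israel J. Math. \textbf{120} (2000), 155--177.

\bibitem{Jin} S.~Jin, \emph{Zagier's central period conjecture and determination of eigenforms by fixed quadratic twists}, arXiv:2612.28377.

\bibitem{Ka} K.~Kato, \emph{$p$-adic Hodge theory and values of zeta functions of modular forms}, Ast\'erisque \textbf{295} (2004), 117--290.

\bibitem{LS} M.~F.~Lim and R.~Sharifi, \emph{Nekov\'a\v{r} duality over $p$-adic Lie extensions of global fields}, Doc. Math. \textbf{18} (2013), 621--678.

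\bibitem{Ma} S.~Marshall, \emph{Bounds for the multiplicities of cohomological automorphic forms on $\GL_2$}, Ann. of Math. \textbf{175} (2012), 1629--1651.

\bibitem{MR} B.~Mazur and K.~Rubin, \emph{Organizing the arithmetic of elliptic curves}, Adv. Math. \textbf{198} (2005), 504--546.

\bibitem{Na} K.~Nakamura, \emph{Zeta morphisms for rank two universal deformations}, Invent. Math. \textbf{234} (2023), 171--290.

\bibitem{Ne} J.~Nekov\'a\v{r}, \emph{Some consequences of a formula of Mazur and Rubin for arithmetic local constants}, Algebra Number Theory \textbf{7} (2013), 1101--1120.

\bibitem{PR87} B.~Perrin-Riou, \emph{Fonctions $L$ $p$-adiques, th\'eorie d'Iwasawa et points de Heegner}, Bull. Soc. Math. France \textbf{115} (1987), 399--456.

\bibitem{PR93} B.~Perrin-Riou, \emph{Fonctions $L$ $p$-adiques d'une courbe elliptique et points rationnels}, Ann. Inst. Fourier \textbf{43} (1993), 945--995.

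\bibitem{Ru} K.~Rubin, \emph{Local units, elliptic units, Heegner points and elliptic curves}, Invent. Math. \textbf{88} (1987), 405--422.

\end{thebibliography}
\end{document}
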